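\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{que}{Question}
\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{fact}[defn]{Fact}

\newcommand{\rk}{\mathrm{rk}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathsf{Q}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\U}{\mathcal{U}}

\begin{document}

\title{Skew fields of finite Cantor rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An infinite skew field of finite Cantor rank is commutative and algebraically closed, in every characteristic. This settles the finite rank case of Wagner's problem on weakly small fields.
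\end{abstract}

Macintyre proved that an infinite $\omega$-stable field is algebraically closed \cite{Mac}. Wagner did the same for small fields \cite{W1}, and Milliet deduced that small skew fields of positive characteristic are commutative \cite{M1}. The proofs of Macintyre and Wagner go through finite extensions, so they need a rank on the Cartesian powers of the field. It has long been asked whether information on subsets of the field itself is enough. A structure is \emph{weakly small} if it has countably many $1$-types over each of its finite subsets. Wagner \cite[Problem 12.5]{W1} and Milliet \cite[Question 3]{M1} ask whether an infinite weakly small field is algebraically closed. This is known in characteristic $2$ \cite{M2}.

The first instance of the problem is Podewski's conjecture \cite{Pod} on \emph{minimal} fields, those whose definable subsets are finite or cofinite. In positive characteristic it was proved by Wagner \cite{W2}, and extended to $d$-minimal fields by Poizat \cite{Po1}. In characteristic zero it is known for large fields (Koenigsmann, see \cite{BF}), for almost linear ones \cite{KTW} and for bounded ones \cite{CFTY}; the last paper lists the general case as open. Minimal and $d$-minimal fields have Cantor rank one. We treat all finite ranks and all characteristics.

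\begin{thmA}
An infinite skew field of finite Cantor rank is commutative and algebraically closed.
\end{thmA}

The hypothesis bears on definable sets in one variable, in one model. The obstacle, identified for minimal structures in \cite{PT,KTW}, is a definable partial order in which every element lies below all but finitely many others. We call such an order a \emph{gauge}. Krupi\'nski, Tanovi\'c and Wagner analysed minimal groups with such an order when incomparability is transitive \cite{KTW}. We need no assumption on the order.

\begin{thmB}
An abelian group of finite Cantor rank $d$ which carries a gauge has torsion-free rank at most $d$.
\end{thmB}

To prove Theorem B we show that a gauge allows one to define a cyclic subgroup. The boundaries of large finite sets provide a recurrent pattern, by Peierls' contours and Birkhoff's argument on minimal sets. The best approximations to this pattern provide uniformly definable finite sets of any size, an idea adapted from Hieronymi's work on expansions of the real field \cite{Hie}. We do not settle the weakly small problem in infinite rank; the last section says where finiteness is used.

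\section{Preliminaries}

We work inside one structure, in any language, and never pass to an elementary extension. \emph{Definable} means definable with parameters, and quotients by definable equivalence relations are allowed. \emph{Almost all} means all but finitely many.

\begin{defn}
Let $D$ be a definable set. A \emph{type} is a point of the Stone space $S(D)$ of the Boolean algebra of definable subsets of $D$. The rank of a type is its Cantor--Bendixson rank. The \emph{Cantor rank} $\rk X$ of a definable $X\subset D$ is the largest rank of a type containing $X$.
\end{defn}

Thus $\rk X\geq\alpha+1$ if and only if $X$ has infinitely many disjoint definable subsets of rank at least $\alpha$. This is the rank of \cite{M1} computed over the whole structure; see also \cite{Po2}. It does not increase under reducts or definable quotients. In a countable language, a structure of ordinal rank is weakly small. The following properties are standard.

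\begin{fact}\label{basic}
Suppose that $\rk D$ is an ordinal.
\begin{itemize}
\item[(i)] A definable subset lies in finitely many types of its own rank. Every type $r$ contains a set which lies in no other type of rank at least that of $r$; we say that this set \emph{isolates} $r$.
\item[(ii)] If $D$ is infinite, it has an infinite definable subset which is minimal.
\item[(iii)] If $D$ is a group, it satisfies the descending chain condition on definable subgroups, and a definable subgroup of infinite index has smaller rank.
\end{itemize}
\end{fact}

\begin{lem}[compare \cite{M2}]\label{fibres}
A definable surjection whose fibres have bounded finite size preserves the Cantor rank.
\end{lem}

\begin{proof}
The induced map between Stone spaces is open and has finite fibres. So a point is isolated exactly when its image is. The same holds after each Cantor--Bendixson derivation.
\end{proof}

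\begin{defn}
A \emph{gauge} on an infinite definable set $D$ is a definable strict partial order $<$ such that, for every $x$, the \emph{window} $W(x)=\{y\in D: x\not<y\}$ is finite.
\end{defn}

The window $W(x)$ contains $x$ and is closed downwards. Any finite set lies in $W(x)$ for almost all $x$. A non-empty set $Z\subset D$ has minimal elements, and for each $z\in Z$ they all lie in $W(z)$.

\begin{lem}\label{gauge}
Let $D$ and $C$ be infinite, and let $(B_c)_{c\in C}$ be a definable family of finite subsets of $D$. If each element of $D$ lies in almost all $B_c$, then $D$ has a gauge.
\end{lem}

\begin{proof}
Put $C(x)=\{c: x\notin B_c\}$, and let $x<y$ mean $C(x)\subsetneq C(y)$. Given $x$, pick $c_0\notin C(x)$. Then $x<y$ for every $y$ outside the finitely many sets $B_c$ with $c\in C(x)\cup\{c_0\}$.
\end{proof}

In particular, infinite definable subsets and quotients of a set with a gauge have gauges: use the traces or images of the windows.

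\section{Abelian groups with a gauge}

Theorem B will follow from its simplest case.

\begin{prop}\label{main}
Let $Y$ be an abelian group of finite Cantor rank which contains $\Z^2$ and has no proper infinite definable subgroup. Then $Y$ has no gauge.
\end{prop}

Until the end of its proof, let $Y$ be such a group, written additively. Fix a subgroup $\Z^2\leq Y$, and suppose that $<$ is a gauge on $Y$.

For $S\subset Y$ and $d\in Y$, write $S_d=\{x: x+d\in S\}$. If $S_d=S$, then $d$ is a \emph{period} of $S$. The sets $\emptyset$ and $Y$ are \emph{trivial}. Give $2^Y$ the product topology. A set is \emph{externally definable} if it lies in the closure $\overline{\X}$ of a definable family $\X$. We always take $\X$ to be closed under translation.

\begin{lem}\label{periods}
A non-trivial externally definable set has finitely many periods.
\end{lem}

\begin{proof}
Let the set lie in $\overline{\X}$. For $t\in Y$, let $P(t)$ be the group of common periods of all those members of $\overline{\X}$ which have period $t$. By translation, $g\notin P(t)$ if and only if one of these members contains exactly one of $0$ and $g$. By compactness of $2^Y$, this happens if and only if, for every $x$, some $X\in\X$ contains exactly one of $0$ and $g$ and agrees with $X_t$ on $W(x)$. So $P(t)$ is definable uniformly in $t$. It contains $t$, and it is finite or equal to $Y$.

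The set $\Theta=\{t: P(t)\neq Y\}$ is therefore definable and consists of torsion elements. It is symmetric and contains every period of our set. We show that it is finite.

Let $\Theta_k$ be the sum of $k$ copies of $\Theta$, and choose $k$ with $\rk\Theta_{k+1}=\rk\Theta_k$. Let $r$ be a type of maximal rank in $\Theta_k$, and let $G$ be its stabiliser under translation. Then $G\subset\Theta_{2k}$. The types $r+t$ with $t\in\Theta$ have maximal rank in $\Theta_{k+1}$, so $\Theta$ meets only finitely many cosets of $G$. Hence $\langle\Theta\rangle/G$ is generated by finitely many torsion elements, and is finite. It follows that $\langle\Theta\rangle=\Theta_l$ for some $l$. This is a definable torsion subgroup. It is proper, hence finite.
\end{proof}

We now look at boundaries. Tile the plane by unit squares centred at the points of $\Z^2$. The \emph{boundary} of $T\subset\Z^2$ is the plane graph formed by the sides which separate a point of $T$ from a point outside $T$. All its vertices have even degree, and taking boundaries commutes with symmetric differences. Its connected components are the \emph{contours} of $T$. The contours of a set $S\subset Y$ are those of the sets $S_y\cap\Z^2$, for $y\in Y$. Diameters refer to the supremum norm.

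\begin{lem}\label{contours}
Suppose that all contours of $S\subset Y$ have diameter at most $N$, and let $B=[-N-2,N+2]^2\subset\Z^2$. There is a $\Z^2$-invariant set $S'$, which is a Boolean combination of translates of $S$, such that $x\in S'$ if $x+B\subset S$, and $x\notin S'$ if $x+B$ misses $S$.
\end{lem}

\begin{proof}
Work in one coset of $\Z^2$. A contour $\gamma$ is a finite graph with even degrees. So it is the boundary of a unique finite set $I(\gamma)$, which lies in the convex hull of $\gamma$. Let $S'$ be the symmetric difference of $S$ and all the $I(\gamma)$. It has empty boundary, so it is constant on the coset. A contour with $x\in I(\gamma)$ stays within distance $N$ of $x$. Thus membership of $x$ in $S'$ is computed by a fixed rule from the restriction of $S$ to $x+B$. If $S$ is constant there, no such contour exists.
\end{proof}

Call $S$ \emph{recurrent} if, for every finite $V\subset Y$, there are infinitely many $\varepsilon$ such that $S_\varepsilon$ and $S$ agree on $V$.

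\begin{lem}\label{recurrent}
If the contours of the members of $\X$ have unbounded diameters, then $\overline{\X}$ contains a non-trivial recurrent set.
\end{lem}

\begin{proof}
Let $o=(\frac12,\frac12)$, and let $\mathcal Z$ be the set of those $S\in\overline{\X}$ for which $o$ lies on an infinite contour of $S\cap\Z^2$. It is closed, and non-empty by compactness. For $S\in\mathcal Z$, let $C(S)$ be the infinite set of $\varepsilon\in\Z^2$ such that $o+\varepsilon$ lies on that contour. Call a subset of $\mathcal Z$ \emph{invariant} if, together with any $S$, it contains $S_\varepsilon$ for all $\varepsilon\in C(S)$. The set $\mathcal Z$ is invariant, so by Zorn's Lemma it has a minimal non-empty closed invariant subset $\mathcal Z_0$.

Pick $S\in\mathcal Z_0$. Let $\mathcal Z_1\subset\mathcal Z_0$ consist of the $T$ every neighbourhood of which contains $S_\varepsilon$ for infinitely many $\varepsilon\in C(S)$. It is closed and non-empty. It is also invariant. Indeed, if $\delta\in C(T)$, a finite path joins $o$ to $o+\delta$ in the boundary of $T$; so $\varepsilon+\delta\in C(S)$ whenever $\varepsilon\in C(S)$ and $S_\varepsilon$ is close enough to $T$. By minimality $S\in\mathcal Z_1$, so $S$ is recurrent.
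\end{proof}

\begin{lem}\label{generic}
There is a unique type $p\in S(Y)$ with infinite stabiliser. It is invariant under all translations, and it is definable.
\end{lem}

\begin{proof}
Such types exist, since $Y$ permutes the finitely many types of maximal rank. Let $r$ be one. For definable $X$, the set $\{x: X_x\in r\}$ is a limit of translates of $X$, and every element of the stabiliser of $r$ is a period of it. It is trivial by Lemma \ref{periods}. So $r$ is invariant.

Call a set \emph{thick} if it contains a translate of every finite set. Every member of an invariant type is thick. We claim that a definable set $X$ and its complement cannot both be thick. Suppose that they are.

If the contours of $X$ have bounded diameter, Lemma \ref{contours} gives a non-trivial definable set which is $\Z^2$-invariant, against Lemma \ref{periods}. Otherwise the closure of the family of translates of $X$ contains a non-trivial recurrent set $S$. As $S$ has finitely many periods, the set of its translates has no isolated point. But that closure is the image of the scattered compact space $S(Y)$ under the continuous map $r\mapsto\{x: X_x\in r\}$, so it is scattered. This proves the claim.

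Hence $p$ is unique, and $X\in p$ if and only if $X$ contains a translate of every window. This condition is first-order.
\end{proof}

Write $\G y\,\varphi(y)$ when $\varphi$ defines a member of $p$. This quantifier preserves definability and commutes with negation. Put $m=\rk Y+1$.

\begin{lem}\label{sums}
Let $\U_1,\dots,\U_m$ be non-principal ultrafilters on $Y$, and let $X\in p$. Then for $\U_1$-most $d_1$, for $\U_2$-most $d_2$, \dots, for $\U_m$-most $d_m$, we have $d_1+\dots+d_m\in X$.
\end{lem}

\begin{proof}
Let $r_0$ be the type of $0$, and let $r_j$ be the limit of $d+r_{j-1}$ along $\U_{m+1-j}$. We want $r_m=p$. If $r_{j-1}=p$, then $r_j=p$. Otherwise $r_{j-1}$ has finite stabiliser. Every neighbourhood of $r_j$ then contains infinitely many translates of $r_{j-1}$, so $r_j$ has larger rank. The rank cannot increase $m$ times.
\end{proof}

The next lemma extracts a forest from a recurrent set. Here $d\leq d'$ means $d<d'$ or $d=d'$.

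\begin{lem}\label{forest}
Let $S$ be a recurrent set with no non-zero period. There is a partial order $\trianglelefteq$ on $Y$ such that:
\begin{itemize}
\item[(i)] $d\trianglelefteq d'$ implies $d\leq d'$, and the predecessors of any element form a finite chain;
\item[(ii)] every element has infinitely many immediate successors;
\item[(iii)] $\trianglelefteq$ is defined from $S$ by a first-order formula, and on any finite set this formula defines the same relation when $S$ is replaced by a sufficiently close $X\in 2^Y$.
\end{itemize}
\end{lem}

\begin{proof}
For $a\neq b$, let $\Delta(a,b)$ be the finite non-empty set of minimal elements of the symmetric difference of $S_a$ and $S_b$. Put
$$V(d)=\bigcup\{\Delta(a,b): a\leq d,\ b\in W(a),\ b\neq a\}.$$
This set is finite and increases with $d$. Let $d\trianglelefteq d'$ mean that $S_d$ and $S_{d'}$ agree on $V(d)$.

(i) If $d'\neq d$ and $d\not<d'$, then $\Delta(d,d')\subset V(d)$, so $d\trianglelefteq d'$ fails. Transitivity follows, as $V$ is increasing. Now let $a$ and $b$ be distinct predecessors of $d$. If they were incomparable for $<$, the sets $S_a$ and $S_b$ would both agree with $S_d$ on $\Delta(a,b)\subset V(a)\cap V(b)$, which is absurd. If $a<b$, then both agree with $S_d$ on $V(a)$, so $a\trianglelefteq b$.

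(ii) Let $b_1,\dots,b_n$ be immediate successors of $d$, where $n\geq0$. By recurrence there is $d'\neq d$ such that $S_{d'}$ agrees with $S_d$ on $V(d)$ and on every $\Delta(b_i,d)$. Then $d\trianglelefteq d'$. Since $\Delta(b_i,d)\subset V(b_i)$, no $b_i$ is a predecessor of $d'$. So the chain from $d$ to $d'$ passes through a new immediate successor of $d$.

(iii) If $S_a$ and $S_b$ differ at $x$, then $\Delta(a,b)$ depends only on their restrictions to $W(x)$. So $V(d)$, and the truth of $d\trianglelefteq d'$, are determined by finitely many values of $S$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
Let $\X$ be the family of translates of windows. These are finite sets which contain arbitrarily large squares of $\Z^2$, so their contours have unbounded diameters by Lemma \ref{contours}. Lemma \ref{recurrent} gives a non-trivial recurrent $S\in\overline{\X}$. Its group of periods $\Pi$ is finite. The quotient $Y/\Pi$ satisfies our hypotheses and has a gauge. Replacing $Y$, $S$ and $\X$ by their images, we may assume that $S$ has no non-zero period. From now on, $\X$ is just a definable family with $S\in\overline{\X}$.

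Fix $e\in Y$ of infinite order. We show that the sets $\{0,e,\dots,ne\}$ all belong to one definable family of finite sets. Given $n$, put $x_i=ie$ for $0\leq i\leq n$. Choose $u$ such that $W(u)$ contains every $x_i$. Choose $v$ such that the sets $S_x$ with $x\in W(u)$ have pairwise distinct traces on $W(v)$. Let $\Phi(y_0,\dots,y_n)$ be the formula
\begin{center}
``there is $X'\in\X$ such that $X'_{y_i}$ agrees with $S_{x_i}$ on $W(v)$ for every $i$''.
\end{center}
It is first-order, since it mentions only finitely many values of $S$.

\smallskip
\emph{Step 1: $\G y_0\cdots\G y_n\,\Phi$ holds.} Let $R_i$ be the set of $y$ such that $S_y$ agrees with $S_{x_i}$ on $W(v)$. As $S\in\overline{\X}$, the formula $\Phi$ holds on $R_0\times\dots\times R_n$. By recurrence, $S_\varepsilon$ tends to $S$ along some non-principal ultrafilter $\U$. If $y\in R_i$, then $y+\varepsilon\in R_i$ for $\U$-most $\varepsilon$. Starting from $x_i\in R_i$ and applying Lemma \ref{sums} with all ultrafilters equal to $\U$, we see that $R_i$ meets every member of $p$. If $\G y_0\cdots\G y_n\,\neg\Phi$ held, we could therefore choose $y_0\in R_0,\dots,y_n\in R_n$ in turn so as to satisfy $\neg\Phi$. This is impossible.

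\smallskip
\emph{Step 2: a uniformly definable solution of $\Phi$.} We grow $m$ branches of the forest of Lemma \ref{forest}. Put $d_{-1}^1=\dots=d_{-1}^m=0$. For $i=0,\dots,n$ in turn, we choose $d_i^1,\dots,d_i^m$ such that:
\begin{itemize}
\item $d_i^j$ is an immediate successor of $d_{i-1}^j$ for $\trianglelefteq$;
\item each new element lies above all the earlier ones for $<$;
\item $y_i=d_i^1+\dots+d_i^m$ satisfies $\G z_{i+1}\cdots\G z_n\,\Phi(y_0,\dots,y_i,z_{i+1},\dots,z_n)$.
\end{itemize}
By Step 1 and induction, the last condition asks that $y_i$ lie in a certain member of $p$. The second condition excludes finitely many values at each choice. So Lemma \ref{sums} applies, with $\U_j$ concentrated on the immediate successors of $d_{i-1}^j$.

The $j$th branch $\{d_0^j,\dots,d_n^j\}$ is the set of $a\neq0$ such that $a\leq d_n^j$ and $0\trianglelefteq a\trianglelefteq d_n^j$. The $m$ branches are disjoint, and their union is a chain for $<$. The $y_i$ are exactly the sums of $m$ consecutive elements of this chain of which the first lies on the first branch. Only a finite part of $\trianglelefteq$ is involved, so by Lemma \ref{forest}(iii) we may replace $S$ by a close enough $X\in\X$. Thus $\{y_0,\dots,y_n\}$ is defined from $X$ and $d_n^1,\dots,d_n^m$ by a formula which does not depend on $n$.

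\smallskip
\emph{Step 3: decoding.} Take $X$ so that it also agrees with $S$ on $W(u)+W(v)$. Let $X'$ witness $\Phi(y_0,\dots,y_n)$. By the choice of $v$, the set $\{0,e,\dots,ne\}$ equals
$$\{x\in W(u): X_x\text{ agrees with }X'_y\text{ on }W(v)\text{ for some }y\in\{y_0,\dots,y_n\}\}.$$
Letting all the parameters vary, we obtain a definable family $\mathcal F$ which does not depend on $n$. Each of its members lies in a window, and so is finite.

Now $x\in\{0,e,2e,\dots\}$ if and only if some $F\in\mathcal F$ contains $0$ and contains $y+e$ for every $y\in F\setminus\{x\}$. So $\Z e$ is definable. It is infinite, and it is proper because $Y$ contains $\Z^2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $A$ be the group. Take a chain $0=P_0<\dots<P_l$ of definable subgroups with infinite quotients, of maximal length. Then $l\leq d$, and $P_l$ has finite index in $A$. If the torsion-free rank of $A$ exceeds $d$, some quotient $P_{i+1}/P_i$ contains $\Z^2$. By maximality, every definable subgroup of this quotient is finite or has finite index. Its smallest definable subgroup of finite index contains a copy of $\Z^2$, has no proper infinite definable subgroup, and has a gauge. This contradicts Proposition \ref{main}.
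\end{proof}

\section{Fields of finite Cantor rank}

Let $K$ be an infinite commutative field of finite Cantor rank, possibly with extra structure. Fix a minimal definable set $J\subset K$.

\begin{lem}\label{fat}
There is a definable map $g:J^h\to K$, for some $h$, such that $g(I^h)=K$ for every cofinite $I\subset J$.
\end{lem}

\begin{proof}
For a tuple $\bar\lambda$ in $K$, let $\rho(\bar\lambda)$ be the least rank of $\sum_i\lambda_iI$ as $I$ ranges over the cofinite subsets of $J$. Choose $\bar\lambda$ with $\rho(\bar\lambda)$ maximal. Let $I$ be cofinite, put $A=\sum_i\lambda_iI$, and let $t\in K$.

Suppose that the sets $A+tc$, for $c\in I$, are pairwise disjoint. Then for every cofinite $I'\subset I$, the set $\sum_i\lambda_iI'+tI'$ contains infinitely many disjoint translates of $\sum_i\lambda_iI'$. This gives $\rho(\bar\lambda,t)>\rho(\bar\lambda)$, which is impossible. So $t=(a-a')/(c-c')$ for some $a,a'\in A$ and distinct $c,c'\in I$. Define $g(\bar x,\bar x',c,c')$ to be $\sum_i\lambda_i(x_i-x_i')/(c-c')$, or $0$ if $c=c'$.
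\end{proof}

Write $\Q c$ for ``for almost all $c\in J$''. A definable $I\subset J$ is cofinite if and only if $g(I^h)=K$. So this quantifier preserves definability. It commutes with negation, as $J$ is minimal.

\emph{Until Theorem \ref{field}, assume that $K$ is not algebraic over a finite field.}

\begin{prop}\label{fubini}
For every definable $R\subset J^2$, the statements $\Q x\,\Q c\,R(x,c)$ and $\Q c\,\Q x\,R(x,c)$ are equivalent.
\end{prop}

\begin{proof}
If not, we may assume that the first holds and the second fails. Let $I$ be the cofinite set of $x$ for which $R(x,c)$ holds for almost all $c$. For almost all $c$, the set $I_c=\{x\in I:R(x,c)\}$ is finite; keep only those $c$. The sets $g(I_c^h)$ are finite, and by Lemma \ref{fat} each element of $K$ lies in almost all of them. So $K^\times$ has a gauge by Lemma \ref{gauge}. But $K^\times$ contains $\mathbb Q^\times$ or $\mathbb F_p(t)^\times$, so it has infinite torsion-free rank. This contradicts Theorem B.
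\end{proof}

Consequently any string of quantifiers $\Q$ may be permuted. Call a definable $Z\subset J^k$ \emph{large} if $\Q c_1\cdots\Q c_k\,(\bar c\in Z)$. The large sets form a type on $J^k$.

\begin{lem}\label{cover}
Let $(Z_b)$ be a definable family of subsets of $J^k$. If every finite subset of $J^k$ lies in some $Z_b$, then some $Z_b$ is large.
\end{lem}

\begin{proof}
Composing with $g$, we may assume that $b$ ranges over some $J^n$.

Suppose first that $k=1$. It suffices to show that no definable family $(Z_b)_{b\in J^n}$ of finite sets satisfies
$$\Q c_1\cdots\Q c_{n+1}\ \exists b\ (c_1,\dots,c_{n+1}\in Z_b).$$
This is clear for $n=0$. Suppose that such a family exists for some $n>0$. For a large set of tuples $(c_1,\dots,c_n)$, infinitely many $b$ satisfy $c_1,\dots,c_n\in Z_b$. So some coordinate of $b$ takes almost all values, and on a large set this is the same coordinate, say $b_1$. That is,
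$$\Q c_1\cdots\Q c_n\,\Q b_1\ \exists b_2\cdots\exists b_n\ (c_1,\dots,c_n\in Z_b).$$
Moving $\Q b_1$ to the front and fixing $b_1$, we get such a family for $n-1$. We conclude by induction on $n$.

Now let $k>1$, and let $Z_b(c)\subset J^{k-1}$ be the fibre over $c\in J$. For finite $B\subset J$, induction on $k$ gives $b$ such that $\bigcap_{c\in B}Z_b(c)$ is large. So the case $k=1$ applies to the sets $\{c: Z_b(c)\text{ is large}\}$, and one of them is cofinite.
\end{proof}

\begin{prop}\label{unique}
The field $K$ has a unique type $p$ of maximal rank. It is definable and invariant under translation, and the associated quantifier $\G$ commutes with itself.
\end{prop}

\begin{proof}
A definable map $f:J^k\to K$ determines a definable type $r_f$, made of the sets whose preimage is large. Choose $f$ such that $r=r_f$ has the greatest possible rank $\rho$. Let $G$ be the additive stabiliser of $r$. If $A$ isolates $r$, then $G=\{x: A-x\in r\}$, so $G$ is definable.

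Let $\lambda\in K^\times$, and let $r'$ be the type determined by $(c,\bar c)\mapsto\lambda c+f(\bar c)$. Its rank is at most $\rho$. A set isolating $r'$ belongs to $\lambda c+r$ for almost all $c$, and these types have rank $\rho$. So $\lambda c+r=r'$ for almost all $c$. Hence $\lambda^{-1}G$ contains all differences of elements of some cofinite subset of $J$. By the descending chain condition, $\bigcap_{\lambda\neq0}\lambda^{-1}G$ is a finite intersection. It is therefore a non-zero ideal, and $G=K$.

Let $s$ be any type of maximal rank. The affine group permutes the finitely many such types. The translations fixing all of them form an ideal of finite index, so $s$ is invariant under translation too. Suppose that some $X$ lies in $s$ but not in $r$. Put $Z_x=\{\bar c\in J^k: x+f(\bar c)\in X\}$ for $x\in K$. No $Z_x$ is large, since $r$ is invariant. Every finite subset of $J^k$ lies in some $Z_x$, since finitely many translates of $X$ have a common point. This contradicts Lemma \ref{cover}, so $s=r$.

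Finally, $\G x\,\varphi(x)$ means $\Q c_1\cdots\Q c_k\,\varphi(f(\bar c))$, so $\G$ commutes with itself by Proposition \ref{fubini}.
\end{proof}

Call a definable $Z\subset K^n$ \emph{generic} if $\G x_1\cdots\G x_n\,(\bar x\in Z)$. The order of the quantifiers is irrelevant. Generic sets are non-empty and closed under finite intersections. They include the complement of the zero set of any non-zero polynomial. The next lemma replaces the rank on $K^n$ that we lack.

\begin{lem}\label{image}
If $u_1,\dots,u_n\in K[x_1,\dots,x_n]$ are algebraically independent over $K$, then the image of $(u_1,\dots,u_n):K^n\to K^n$ is generic.
\end{lem}

\begin{proof}
By Steinitz exchange, we may number the variables so that every tuple $\psi_j=(u_1,\dots,u_j,x_{j+1},\dots,x_n)$ is algebraically independent. Each $x_i$ satisfies a non-trivial polynomial equation over each ring $K[\psi_j]$. Let $U\subset K^n$ be the set where none of the leading coefficients of these equations vanishes. Then $U$ is generic, and each $\psi_j$ has fibres of bounded size on $U$.

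Let $1\leq j\leq n$, and fix a value $b$ of $(u_1,\dots,u_{j-1},x_{j+1},\dots,x_n)$. Let $U_b\subset U$ be the corresponding level set. The functions $x_j$ and $u_j$ have bounded fibres on $U_b$. Their images are the fibres over $b$ of $\psi_{j-1}(U)$ and of $\psi_j(U)$. These two subsets of $K$ have the same rank by Lemma \ref{fibres}, so one lies in $p$ if and only if the other does. Putting the $j$th quantifier last, we see that $\psi_{j-1}(U)$ is generic if and only if $\psi_j(U)$ is. As $\psi_0(U)=U$, the result follows.
\end{proof}

\begin{thm}\label{field}
An infinite commutative field of finite Cantor rank is algebraically closed.
\end{thm}

\begin{proof}
As a pure field, $K$ is weakly small, and an infinite weakly small field contains all roots of unity \cite[Section 2]{M2}. This settles the case where $K$ is algebraic over a finite field. In the other case, Proposition \ref{unique} and Lemma \ref{image} apply.

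In positive characteristic, the image of the Frobenius map has the rank of $K$. It lies in $p$, so it meets all its additive cosets, and equals $K$. Thus $K$ is perfect.

Suppose that $E/K$ has finite degree $n>1$. For an \'etale $K$-algebra of dimension $n$, the non-leading coefficients of the characteristic polynomial are $n$ algebraically independent polynomial functions. Indeed, over the algebraic closure they become, up to sign, the elementary symmetric functions. Apply Lemma \ref{image} to $E$ and to the split algebra $K^n$. We obtain a monic polynomial of degree $n$, with non-zero discriminant, which splits over $K$ and is the characteristic polynomial of some $\beta\in E$. Then $\beta\in K$, so this polynomial is $(T-\beta)^n$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $D$ be the skew field. If $D^\times$ is a torsion group, then $D$ is commutative by Jacobson's theorem \cite{Her}, and Theorem \ref{field} applies. Otherwise let $a$ have infinite order. The centre $k$ of the centraliser of $a$ is an infinite definable commutative field. A left $k$-subspace of dimension $n$ has rank at least $n$, so $D$ has finite dimension over $k$. Hence $D$ embeds in a matrix ring over $k$ and satisfies a polynomial identity. By Kaplansky's theorem \cite{Her}, it has finite dimension over its centre. The centre is therefore infinite, and algebraically closed by Theorem \ref{field}. So it equals $D$.
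\end{proof}

\section{Open problems}

\subsection{Infinite rank}
Finiteness of the rank is used in two essential ways. It makes a minimal set generate the field in boundedly many steps, so that an asymmetry on that set yields finite windows on the whole field. It also makes the rank of iterated sums stabilise. Neither argument is available in infinite rank, and Wagner's problem remains open there. The next case to consider is the following.

\begin{que}
Is an infinite field of ordinal Cantor rank algebraically closed?
\end{que}

A minimal field has the property below, but our proof uses far more than this property.

\begin{que}
Suppose that every non-constant rational function over an infinite field $K$ takes almost all values in $K$. Is $K$ algebraically closed?
\end{que}

\subsection{Groups}
The contours require two independent directions. For minimal abelian groups, Theorem B leaves torsion-free rank one undecided.

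\begin{que}
Must an abelian group of finite Cantor rank which carries a gauge be a torsion group?
\end{que}

\begin{thebibliography}{99}

\bibitem{BF} L. Bary-Soroker and A. Fehm, \emph{Open problems in the theory of ample fields}, arXiv:1106.1310.

\bibitem{CFTY} G. Conant, J. Freitag, C. Terry and J. Ye, \emph{Progress on the Stable Fields Conjecture}, arXiv:2611.31356.

\bibitem{Her} I. N. Herstein, \emph{Noncommutative rings}, Mathematical Association of America, 1968.

\bibitem{Hie} P. Hieronymi, \emph{Defining the set of integers in expansions of the real field by a closed discrete set}, Proc. Amer. Math. Soc. 138 (2010).

\bibitem{KTW} K. Krupi\'nski, P. Tanovi\'c and F. O. Wagner, \emph{Around Podewski's conjecture}, Fund. Math. 222 (2013).

\bibitem{Mac} A. Macintyre, \emph{On $\omega_1$-categorical theories of fields}, Fund. Math. 71 (1971).

\bibitem{M1} C. Milliet, \emph{Small skew fields}, arXiv:1104.0289.

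\bibitem{M2} C. Milliet, \emph{Fields and rings with few types}, arXiv:1104.0288.

\bibitem{PT} A. Pillay and P. Tanovi\'c, \emph{Generic stability, regularity, and quasiminimality}, in Models, logics, and higher-dimensional categories, CRM Proc. Lecture Notes 53, 2011.

\bibitem{Pod} K.-P. Podewski, \emph{Minimale Ringe}, Math.-Phys. Semesterber. 22 (1973), 193--197.

\bibitem{Po1} B. Poizat, \emph{Quelques tentatives de d\'efinir une notion g\'en\'erale de groupes et de corps de dimension un et de d\'eterminer leurs propri\'et\'es alg\'ebriques}, Confluentes Math. 1 (2009).

\bibitem{Po2} B. Poizat, \emph{Groups of small Cantor rank}, J. Symbolic Logic 75 (2010).

\bibitem{W1} F. O. Wagner, \emph{Small fields}, J. Symbolic Logic 63 (1998), 995--1002.

\bibitem{W2} F. O. Wagner, \emph{Minimal fields}, J. Symbolic Logic 65 (2000).

\end{thebibliography}

\end{document}
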